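\documentclass[a4paper, reqno, 11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{abstract}
We prove that every self-similar measure on the real line whose support is an interval belongs to the Nevai class, that is, the recurrence coefficients of its orthogonal polynomials converge.
No separation condition is assumed, and the measure may be singular.
In particular, every infinite Bernoulli convolution with contraction ratio at least $1/2$ and arbitrary weights belongs to the Nevai class, as was conjectured by Ngai, Tang, Tran and Yuan.
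The proof uses dual variables, given by the transpose of the self-similarity relation, to show that the local shapes of the measure form too few patterns to resonate with the orthogonal polynomials.
\end{abstract}

\title[Self-similar measures and the Nevai class]{Self-similar measures supported on an interval belong to the Nevai class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Self-similar measures, Bernoulli convolutions, orthogonal polynomials, Nevai class, Verblunsky coefficients, dual variables, singular measures}
\subjclass[2020]{Primary 42C05, 28A80; Secondary 47B36, 60G30}
\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the Borel probability measures $\mu$ on $\mathbb{R}$ which satisfy an equation of the form
\[ \mu = \sum_{i=0}^{N-1} p_i \, \mu \circ f_i^{-1}, \]
where the maps $f_i$ are affine contractions and the weights $p_i$ are positive.
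They are called self-similar measures \cite{H81}.
The classical examples are the infinite Bernoulli convolutions $\nu_{\lambda, p}$, for which $N = 2$, $f_0 (x) = \lambda x$, $f_1 (x) = \lambda x + 1 - \lambda$ and $(p_0, p_1) = (p, 1-p)$.
If $1/2 \le \lambda < 1$, then the support of $\nu_{\lambda, p}$ is $[0,1]$, and yet this measure is often singular.
Erd\H{o}s \cite{E39} proved that it is singular if $p = 1/2$ and $1/\lambda \in (1,2)$ is a Pisot number.
For every $\lambda$, it is also singular if the entropy of $(p, 1-p)$ is smaller than $\log (1/\lambda)$.
See \cite{PSS00} for a survey.

The orthonormal polynomials $P_n$ of $\mu$ satisfy a recurrence relation
\[ x P_n (x) = a_{n+1} P_{n+1} (x) + b_n P_n (x) + a_n P_{n-1} (x), \ \ \ a_n > 0. \]
The measure is said to belong to the Nevai class if $(a_n)$ and $(b_n)$ converge \cite{N79}.
This is the class of the measures whose orthogonal polynomials have ratio asymptotics.
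The basic sufficient condition is Rakhmanov's theorem \cite{R83}: a measure on an interval belongs to the Nevai class if its absolutely continuous part has a density which is positive almost everywhere on this interval.
Singular measures in the Nevai class have been constructed \cite{L91, VM89}, but these constructions do not decide whether a given singular measure belongs to it.

For self-similar measures, this question has been studied numerically.
Heilman, Owrutsky and Strichartz \cite{HOS11} computed the recurrence coefficients of measures satisfying the open set condition.
Ngai, Tang, Tran and Yuan \cite{NTTY22} computed those of Bernoulli convolutions with overlaps.
They conjectured that $\nu_{\lambda, p}$ belongs to the Nevai class for every $\lambda \in [1/2, 1)$ and every $p \in (0,1)$.

We prove this conjecture (Corollary \ref{cor:Bernoulli}).
More generally, we prove that every self-similar measure whose support is an interval belongs to the Nevai class (Theorem \ref{thm:main}).
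The contraction ratios may be different and may be negative, and the overlaps are arbitrary.

One step of our proof resembles the duality used by Okamura \cite{O26} for measures generated by linear fractional transformations.
There, the derivative of the composition of the maps along a word $\sigma$ is a constant multiple of $(1 + y_{\sigma} x)^{-2}$, where the dual variable $y_{\sigma}$ is computed from $\sigma$ by the transposed matrices.
Thus the coarse position enters the local shape of the measure only through dual variables.
For a self-similar measure, the transpose of the self-similarity relation gives a separation of the same kind: the mass of a set near a given position is the pairing of a dual variable, which depends only on the position, with a vector of masses (see \eqref{eq:duality}).
In the presence of overlaps, the dual variables do not lie in a space of bounded dimension.
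However, for suitable large sets of positions, the number of the coordinates which contribute to the pairing is much smaller than the number of the positions (Lemma \ref{lem:dual}).
Hence the local shapes of $\mu$ at these positions form only few patterns.
In contrast, the oscillations of a polynomial of Chebyshev type at these positions behave like independent random variables.
It follows that the two are uncorrelated (Proposition \ref{prop:disjoint}).

On the other hand, we show that if the recurrence coefficients do not converge, then such a correlation exists.
It is detected by a localized Verblunsky coefficient, which is determined by the local shape of $\mu$ (Proposition \ref{prop:local}).
The phase of this coefficient contains the argument of an orthogonal polynomial, which depends on $\mu$ at all scales.
We cancel this argument by comparing two points of the form $f_{\sigma} (x)$ and $f_{\sigma'} (x)$ (Lemmas \ref{lem:compare} and \ref{lem:phase}).

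The following was known before.
An absolutely continuous self-similar measure is equivalent to the Lebesgue measure on its support \cite{MS98, PSS00}, so that Rakhmanov's theorem applies to it.
By a theorem of Shmerkin \cite{Sh14}, this covers $\nu_{\lambda, 1/2}$ for all $\lambda \in (1/2, 1)$ outside a set of Hausdorff dimension zero.
For singular measures, the known results concern averages of the coefficients.
Fischer \cite{F95} studied their arithmetic and geometric means for some self-similar measures.
Regularity in the sense of Stahl and Totik \cite{ST92}, which gives convergence in the Ces\`aro sense \cite{S09}, was proved for classes of measures generated by iterated function systems by Mantica and Totik \cite{MT19} and by Okamura \cite{O26b}.
We are not aware of a published proof of the convergence along all degrees for any singular self-similar measure.
The sources of the other ideas which we use are given in Remark \ref{rem:related}.

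\subsection{Framework and main results}

Fix an integer $N \ge 2$, and write $\mathcal{I}_N \coloneqq \{0, \dots, N-1\}$.
For $i \in \mathcal{I}_N$, let $f_i (x) = r_i x + d_i$ with $0 < |r_i| < 1$, and let $p_i > 0$, where $p_0 + \cdots + p_{N-1} = 1$.
By \cite{H81}, there is a unique compactly supported Borel probability measure $\mu$ on $\mathbb{R}$ such that
\begin{equation}\label{eq:ss}
\mu = \sum_{i \in \mathcal{I}_N} p_i \, \mu \circ f_i^{-1},
\end{equation}
and its support is the union of its images under the maps $f_i$.

\begin{Thm}\label{thm:main}
Assume that the support of $\mu$ is an interval $[x_{-}, x_{+}]$ with $x_{-} < x_{+}$. Then,
\[ \lim_{n \to \infty} a_n = \frac{x_{+} - x_{-}}{4}, \ \ \ \lim_{n \to \infty} b_n = \frac{x_{+} + x_{-}}{2}. \]
\end{Thm}

The following special case is the conjecture in \cite{NTTY22}.

\begin{Cor}\label{cor:Bernoulli}
For every $\lambda \in [1/2, 1)$ and every $p \in (0,1)$, the recurrence coefficients of $\nu_{\lambda, p}$ satisfy $a_n \to 1/4$ and $b_n \to 1/2$ as $n \to \infty$.
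\end{Cor}

By an affine change of variables, {\it we assume from now on that the support of $\mu$ is $[0,1]$.}
We write $\ell$ for the Lebesgue measure, $B(x, \rho)$ for $[x - \rho, x + \rho]$, and $\mathbb{D}$, $\mathbb{T}$ and $\mathbb{H}$ for the open unit disc, the unit circle and the open upper half-plane.
The letters $C$ and $c$ denote positive constants which may change from line to line.
They may depend on the maps, on the weights and on the parameters fixed in a statement, but not on the degree $n$, the scale $\rho$ or the point $x$.

Section \ref{sec:pre} contains estimates for $\mu$ and for polynomials.
Section \ref{sec:dual} introduces the dual variables and proves the absence of correlations.
Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and Section \ref{sec:rem} consists of remarks.

\section{Preliminaries}\label{sec:pre}

\subsection{Masses of small intervals}

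For a word $\sigma = (\sigma_1, \dots, \sigma_k) \in (\mathcal{I}_N)^k$, $k \ge 0$, let
\[ f_{\sigma} \coloneqq f_{\sigma_1} \circ \cdots \circ f_{\sigma_k}, \ \ r_{\sigma} \coloneqq r_{\sigma_1} \cdots r_{\sigma_k}, \ \ p_{\sigma} \coloneqq p_{\sigma_1} \cdots p_{\sigma_k}, \ \ J(\sigma) \coloneqq f_{\sigma} ([0,1]). \]
Let $r_{*} \coloneqq \min_i |r_i|$, and fix $\kappa > 0$ such that $p_i \ge |r_i|^{\kappa}$ for every $i$.
For $\rho > 0$, let $\mathcal{W} (\rho)$ be the set of the words $\sigma$ such that $|r_{\sigma}| \le \rho$ and no proper prefix of $\sigma$ has this property.
If $\rho \ge 1$, then it consists of the empty word.
If $\rho \le 1$, then $r_{*} \rho \le |r_{\sigma}| \le \rho$ for $\sigma \in \mathcal{W} (\rho)$.
By \eqref{eq:ss}, $\mu$ is the sum of $p_{\sigma} \, \mu \circ f_{\sigma}^{-1}$ over $\sigma \in \mathcal{W} (\rho)$.
Let
\[ u_{\rho} (x) \coloneqq \sum_{\sigma \in \mathcal{W} (\rho)} p_{\sigma} 1_{J(\sigma)} (x), \ \ \ x \in [0,1]. \]

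\begin{Lem}\label{lem:u}
Let $x \in [0,1]$ and $0 < \rho' \le \rho$. Then,\\
(1) $(r_{*} \rho' / \rho)^{\kappa} \, u_{\rho} (x) \le u_{\rho'} (x) \le u_{\rho} (x) \le 1$. In particular, $u_{\rho} (x) \ge (r_{*} \rho)^{\kappa}$ if $\rho \le 1$.\\
(2) $u_{\rho} (x) \le \mu (B(x, \rho)) \le C \max \{ u_{\rho} (x') : x' \in B(x, \rho) \cap [0,1] \}$.\\
(3) $u_{\rho} (f_{\sigma} (x)) \ge |r_{\sigma}|^{\kappa} \, u_{\rho} (x)$ for every word $\sigma$, if $\rho \le 1$.
\end{Lem}

\begin{proof}
(1) We may assume that $\rho' \le 1$.
Each word in $\mathcal{W} (\rho')$ extends a unique word in $\mathcal{W} (\rho)$.
For $\sigma \in \mathcal{W} (\rho)$, the intervals $J(\sigma')$ of its extensions $\sigma' \in \mathcal{W} (\rho')$ have union $J(\sigma)$, and the weights $p_{\sigma'}$ have sum $p_{\sigma}$.
Moreover, $p_{\sigma'} / p_{\sigma} \ge |r_{\sigma'} / r_{\sigma}|^{\kappa} \ge (r_{*} \rho' / \rho)^{\kappa}$.
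These facts give (1).

(2) We may assume that $\rho \le 1$.
If $\sigma \in \mathcal{W} (\rho)$ and $x \in J(\sigma)$, then $J(\sigma) \subset B(x, \rho)$, which gives the first inequality.
Take at most $2 / r_{*} + 2$ points of $B(x, \rho) \cap [0,1]$, including its endpoints, with consecutive gaps at most $r_{*} \rho$.
Every $J(\sigma)$, $\sigma \in \mathcal{W} (\rho)$, which meets $B(x, \rho)$ contains one of them.
This gives the second inequality.

(3) If $\sigma' \in \mathcal{W} (\rho)$, then $\sigma \sigma' \in \mathcal{W} (|r_{\sigma}| \rho)$.
Hence, by (1), $u_{\rho} (f_{\sigma} (x)) \ge u_{|r_{\sigma}| \rho} (f_{\sigma} (x)) \ge p_{\sigma} u_{\rho} (x)$.
\end{proof}

The measure $\mu$ is not doubling in general.
The next lemma is a substitute for the doubling property.
For $x \in [0,1]$, let
\[ V_{\rho} (x) \coloneqq \max \left\{ \log \frac{u_{\rho} (x')}{u_{\rho} (x'')} : x', x'' \in B(x, \rho) \cap [0,1] \right\}. \]

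\begin{Lem}\label{lem:V}
The norms $\| V_{\rho} \|_3$ in $L^3 ([0,1], \ell)$ are bounded for $\rho > 0$.
\end{Lem}

The proof uses that $u_{\rho}$ is a sum of two monotone functions on each short interval, so that its oscillation on most of the much shorter intervals is small.

\begin{proof}
Let $L \ge 3 / r_{*}$ and $\rho \le 1$.
Divide $[0,1]$ into intervals of equal length between $r_{*} \rho / 6$ and $r_{*} \rho / 3$.
Let $I$ be one of them, and let $I'$ be its closed $\rho / L$-neighborhood in $[0,1]$.
Since $\ell (I') \le r_{*} \rho$, every $J(\sigma)$, $\sigma \in \mathcal{W} (\rho)$, which meets $I'$ contains an endpoint of $I'$.
Hence $u_{\rho} = u^{+} + u^{-}$ on $I'$, where $u^{+} \ge 0$ is nondecreasing and $u^{-} \ge 0$ is nonincreasing.

Let $m$ and $M$ be the minimum and the maximum of $u_{\rho}$ on $I'$.
The function $\psi \coloneqq \log (u^{+} + m) - \log (u^{-} + m)$ is nondecreasing on $I'$, and we extend it to $\mathbb{R}$ by its values at the endpoints.
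Its total increase $\Delta$ satisfies
\[ \Delta \le 2 \log (2M/m) \le 2 V_{\rho} (x) + 2, \ \ \ x \in I. \]
Since $u_{\rho} \le (u^{+} + m) + (u^{-} + m) \le 3 u_{\rho}$, for $x' < x''$ in $I'$ we have
\[ | \log u_{\rho} (x'') - \log u_{\rho} (x') | \le \log 3 + \psi (x'') - \psi (x'). \]
By this and Lemma \ref{lem:u} (1), there is a constant $C_L$ such that
\[ V_{\rho / L} (x) \le C_L + \psi (x + \rho / L) - \psi (x - \rho / L), \ \ \ x \in I. \]
Furthermore,
\[ \int_I \left( \psi (x + \rho / L) - \psi (x - \rho / L) \right)^3 dx \le \frac{2 \rho}{L} \Delta^3 \le \frac{12}{r_{*} L} \int_I (2 V_{\rho} (x) + 2)^3 \, dx. \]
Summing over $I$ and using Minkowski's inequality, we obtain
\[ \| V_{\rho / L} \|_3 \le C_L + \left( \frac{12}{r_{*} L} \right)^{1/3} \left( 2 \| V_{\rho} \|_3 + 2 \right). \]
Fix $L$ so large that the right hand side is at most $C_L + 1 + \| V_{\rho} \|_3 / 2$.
Since $V_{\rho}$ is uniformly bounded for $\rho \ge 1/L$, the assertion follows by iteration.
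\end{proof}

The next lemma shows that the inequality in Lemma \ref{lem:u} (3) can be reversed in the mean, whatever the overlaps are.

\begin{Lem}\label{lem:compare}
For every word $\sigma$,
\[ \sup_{0 < \rho \le 1} \int_0^1 \left| \log u_{\rho} (f_{\sigma} (x)) - \log u_{\rho} (x) \right| dx < +\infty. \]
\end{Lem}

\begin{proof}
Let $U \coloneqq \log u_{\rho} - \int_0^1 \log u_{\rho} \, d\ell$, which is a bounded function with integral $0$.
By Lemma \ref{lem:u} (3), for every word $\sigma'$,
\begin{equation}\label{eq:one-sided}
U \circ f_{\sigma'} - U - \kappa \log |r_{\sigma'}| \ge 0, \ \ \ \textup{and hence} \ \ \int_{J(\sigma')} U \, d\ell \ge \kappa |r_{\sigma'}| \log |r_{\sigma'}|.
\end{equation}
Every closed interval $I \subset [0,1]$ of positive length contains some $J(\sigma')$ of length at least $r_{*} \ell (I) / 2$.
Indeed, take $\sigma' \in \mathcal{W} (\ell (I) / 2)$ such that $J(\sigma')$ contains the midpoint of $I$.
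We remove such an interval from the closure of each component of $[0,1] \setminus J(\sigma)$, and repeat this with the remaining intervals.
At the $k$-th step, we remove at most $2^k$ intervals, of total length $l_k \le (1 - r_{*} / 2)^{k-1}$.
The removed intervals have disjoint interiors and cover $[0,1] \setminus J(\sigma)$ up to a null set.
By \eqref{eq:one-sided} and the concavity of the logarithm,
\[ \int_{J(\sigma)} U \, d\ell = - \int_{[0,1] \setminus J(\sigma)} U \, d\ell \le \kappa \sum_{k \ge 1} l_k \log \frac{2^k}{l_k} \le C. \]
Thus the nonnegative function $U \circ f_{\sigma} - U - \kappa \log |r_{\sigma}|$ has an integral which is bounded independently of $\rho$.
\end{proof}

\subsection{Polynomials on the unit circle}

Let $\omega$ be the probability measure on $\mathbb{T}$ which is invariant under complex conjugation and whose image under $e^{i \theta} \mapsto (1 - \cos \theta) / 2$ is $\mu$.
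Let
\[ \vartheta (x) \coloneqq \arccos (1 - 2x), \ \ \ \textup{so that} \ \ \vartheta' (x) = \frac{1}{\sqrt{x (1-x)}}, \ \ \ 0 < x < 1. \]
For $w \in \mathbb{H}$, let $Z(w)$ be the solution $z \in \mathbb{D}$ of $(2 - z - z^{-1}) / 4 = w$.
The map $Z$ is a conformal map from $\mathbb{H}$ onto $\mathbb{D} \cap \mathbb{H}$, and near $(0,1)$ it is the analytic continuation of $e^{i \vartheta}$.
The image in $[0,1]$ of an arc of length $1/(2n)$ is an interval of length at least $c / n^2$.
Hence, by Lemma \ref{lem:u} (1) and (2),
\begin{equation}\label{eq:arc}
\omega (\mathsf{A}) \ge c \, n^{-2 \kappa} \ \ \textup{for every arc $\mathsf{A}$ of length $1/(2n)$}.
\end{equation}

Let $\varphi_n$ be the orthonormal polynomials of $\omega$ with positive leading coefficients.
Their coefficients are real.
Let
\[ \varphi_n^{*} (z) \coloneqq z^n \, \overline{\varphi_n (1 / \overline{z})}, \ \ \ \beta_n \coloneqq \varphi_n / \varphi_n^{*}, \ \ \ \alpha_{n-1} \coloneqq - \beta_n (0). \]
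The numbers $\alpha_n$ are the Verblunsky coefficients of $\omega$.
We use the following standard facts \cite[Sections 1.5, 1.7, 2.2 and 13.1]{S05}.
The polynomial $\varphi_n^{*}$ has no zeros in the closed unit disc and is orthogonal to $z, \dots, z^n$, and $\beta_n$ is a finite Blaschke product.
For $n \ge 1$, the Christoffel--Darboux formula
\begin{equation}\label{eq:CD}
K_n (z, \zeta) \coloneqq \sum_{k=0}^{n-1} \varphi_k (z) \overline{\varphi_k (\zeta)} = \frac{\varphi_n^{*} (z) \overline{\varphi_n^{*} (\zeta)} - \varphi_n (z) \overline{\varphi_n (\zeta)}}{1 - z \overline{\zeta}}
\end{equation}
and the Geronimus relations
\begin{equation}\label{eq:Geronimus}
\begin{split}
16 a_{n+1}^2 &= (1 - \alpha_{2n-1})(1 - \alpha_{2n}^2)(1 + \alpha_{2n+1}), \\
2 - 4 b_n &= (1 - \alpha_{2n-1}) \alpha_{2n} - (1 + \alpha_{2n-1}) \alpha_{2n-2}
\end{split}
\end{equation}
hold.
Thus Theorem \ref{thm:main} follows once we show that $\alpha_n \to 0$.

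For $z \in \mathbb{D}$ and $\zeta \in \mathbb{T}$, let $\mathsf{P} (z, \zeta) \coloneqq (1 - |z|^2) / |\zeta - z|^2$, and let
\begin{align*}
W_n (z) &\coloneqq \int_{\mathbb{T}} |\varphi_n|^2 \, \mathsf{P} (z, \cdot) \, d\omega, \\
E_n (z) &\coloneqq \min \left\{ \int_{\mathbb{T}} |Q|^2 \, \mathsf{P} (z, \cdot) \, d\omega : Q \textup{ is a polynomial}, \ \deg Q \le n, \ Q(z) = 1 \right\}.
\end{align*}
We denote the unique minimizer by $Q_{n,z}$.

\begin{Lem}\label{lem:circle}
Let $n \ge 1$ and $z \in \mathbb{D} \setminus \{0\}$. Then,\\
(1) There is a holomorphic function $g_n$ on $\mathbb{D}$, independent of $z$ and real on $(-1,1)$, such that $|g_n| \le 1$, $g_n (0) = 0$ and
\begin{equation}\label{eq:reflection}
z^n \, \overline{Q_{n,z} (1 / \overline{z})} = \frac{\varphi_n^{*} (z)}{\overline{\varphi_n^{*} (z)}} \cdot \frac{h_n (z)}{\overline{1 - \beta_n (z) g_n (z)}}, \ \ \ \textup{where} \ \ h_n \coloneqq \beta_n - \overline{g_n}.
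\end{equation}
Both sides have modulus at most $1$.\\
(2) $E_n (z) \, |\varphi_n^{*} (z)|^2 \le W_n (z)$.\\
(3) If $Q$ is a polynomial with $\deg Q \le n-1$ and $Q(z) = 1$, then
\[ 1 - |z|^2 \le |\varphi_n^{*} (z)|^2 \int_{\mathbb{T}} |Q|^2 \, d\omega, \ \ \ E_n (z) - E_{n+1} (z) \le W_n (z) \int_{\mathbb{T}} |Q|^2 \, d\omega. \]
(4) $1 - |z|^2 \le |\varphi_n^{*} (z)|^2 \le C n^{2 \kappa}$.
\end{Lem}

\begin{proof}
The polynomials in the definition of $E_n (z)$ are those of the form $1 - (\zeta - z) R(\zeta)$ with $\deg R \le n-1$.
The minimum is attained when $R$ is the orthogonal projection of $1 / (\zeta - z)$ in $L^2 (\omega)$ onto the polynomials of degree at most $n-1$.
Hence,
\begin{align}
Q_{n,z} (z') &= \int_{\mathbb{T}} K_n (z', \zeta) \, \frac{\zeta - z'}{\zeta - z} \, \omega (d\zeta), \label{eq:Q} \\
E_n (z) - E_{n+1} (z) &= (1 - |z|^2) \left| \int_{\mathbb{T}} \frac{\overline{\varphi_n (\zeta)}}{\zeta - z} \, \omega (d\zeta) \right|^2. \label{eq:E-diff}
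\end{align}

(1) By \eqref{eq:CD} and \eqref{eq:Q}, $Q_{n,z} = A(z) \varphi_n^{*} - B(z) \varphi_n$, where
\[ A(z) \coloneqq \int_{\mathbb{T}} \frac{\zeta \, \overline{\varphi_n^{*} (\zeta)}}{\zeta - z} \, \omega (d\zeta), \ \ \ B(z) \coloneqq \int_{\mathbb{T}} \frac{\zeta \, \overline{\varphi_n (\zeta)}}{\zeta - z} \, \omega (d\zeta). \]
These functions are holomorphic on $\mathbb{D}$ and real on $(-1,1)$, and $B(0) = 0$.
Since $Q_{n,z} (z) = 1$, we have $A \varphi_n^{*} - B \varphi_n = 1$.
The polynomial $\zeta (\varphi_n^{*} (\zeta) - \varphi_n^{*} (z)) / (\zeta - z)$ is orthogonal to $\varphi_n^{*}$, and hence
\[ A(z) \varphi_n^{*} (z) = \int_{\mathbb{T}} \frac{\zeta}{\zeta - z} \, |\varphi_n (\zeta)|^2 \, \omega (d\zeta). \]
The real part of the right hand side is larger than $1/2$.
Therefore, $g_n \coloneqq B / A$ is holomorphic on $\mathbb{D}$, and $|\beta_n g_n| = |A \varphi_n^{*} - 1| / |A \varphi_n^{*}| < 1$.
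Since $\beta_n$ is a finite Blaschke product, the maximum principle gives $|g_n| \le 1$.
The left hand side of \eqref{eq:reflection} is the value at $z$ of $\overline{A} \varphi_n - \overline{B} \varphi_n^{*} = \overline{A} \varphi_n^{*} h_n$, and $A \varphi_n^{*} (1 - \beta_n g_n) = 1$.
This proves \eqref{eq:reflection}.
Finally, $|1 - \beta_n g_n|^2 - |h_n|^2 = (1 - |\beta_n|^2)(1 - |g_n|^2) \ge 0$.

(2) Take $Q = \varphi_n^{*} / \varphi_n^{*} (z)$ in the definition of $E_n (z)$.

(3) By the Cauchy--Schwarz inequality, $1 \le K_n (z,z) \int |Q|^2 \, d\omega$.
The first inequality follows from this and \eqref{eq:CD}.
Since $(Q(\zeta) - 1) / (\zeta - z)$ is orthogonal to $\varphi_n$, the integral in \eqref{eq:E-diff} is unchanged if the integrand is multiplied by $Q(\zeta)$.
The second inequality then follows from the Cauchy--Schwarz inequality.

(4) The lower bound is (3) for $Q = 1$.
By Bernstein's inequality, $|\varphi_n^{*}|$ is at least half of its maximum over $\mathbb{T}$ on some arc of length $1/(2n)$.
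Since $\varphi_n^{*}$ has norm $1$, the upper bound follows from \eqref{eq:arc} and the maximum principle.
\end{proof}

\subsection{Rescaled measures}

For $n \ge 1$ and $x \in (0,1)$, let $\omega_{n,x}$ be the image of $\omega / u_{1/n} (x)$ under the map
\[ e^{i (\vartheta (x) + t/n)} \mapsto t \in [- \pi n, \pi n). \]
Intervals in the variable $t$ are understood modulo $2 \pi n$.
Let $Y_n (x)$ be the smallest number $Y \ge 1$ such that
\begin{equation}\label{eq:Y}
\left| \log \omega_{n,x} (B(t, 1/4)) \right| \le Y \sqrt{1 + |t|}, \ \ \ |t| \le \pi n.
\end{equation}

\begin{Lem}\label{lem:Y}
For every compact interval $I \subset (0,1)$, we have $\sup_n \int_I Y_n^3 \, d\ell < +\infty$.
\end{Lem}

\begin{proof}
By \eqref{eq:arc} and Lemma \ref{lem:u} (1), the left hand side of \eqref{eq:Y} is at most $C \log (2n)$.
Hence, it suffices to consider large $n$ and $|t| \le \sqrt{n}$.
Let $x \in I$.
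The arc corresponding to $B(t, 1/4)$ then lies in a fixed compact subset of the open upper semicircle.
Its image $I'$ in $[0,1]$ satisfies
\[ B(x', c/n) \subset I' \subset B(x, 2^k / n) \]
for some $x'$ and some integer $k \ge 0$ with $2^k \le C (1 + |t|)$.
We have $\omega_{n,x} (B(t, 1/4)) = \mu (I') / (2 u_{1/n} (x))$.
By Lemma \ref{lem:u} (1) and (2), the logarithm of this ratio has absolute value at most $C (k+1) + V_{2^k / n} (x)$.
Therefore,
\[ Y_n (x) \le C + C \sum_{k \ge 0} 2^{-k/2} \, V_{2^k / n} (x), \]
and the assertion follows from Lemma \ref{lem:V}.
\end{proof}

For $d \ge 0$, let $\mathcal{P}_{n,d}$ be the linear span of the entire functions $t \mapsto e^{ikt/n}$, where $k$ is an integer with $0 \le k \le d$.
These are the polynomials of degree at most $d$, written in the variable $t$.
For such a function $F$, let
\[ \| F \|_{n,x}^2 \coloneqq \int \frac{|F(t)|^2}{1 + t^2} \, \omega_{n,x} (dt). \]

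\begin{Lem}\label{lem:growth}
For $0 < \delta \le 1$ and $n \ge 1$, there is $S_{n, \delta} \in \mathcal{P}_{n, \delta n}$ such that the following hold for every $x \in (0,1)$ and every $F \in \mathcal{P}_{n,n}$.\\
(1) $|S_{n, \delta}| \le 1$ on $\mathbb{R}$, and $|S_{n, \delta} (t) - 1| \le e^{\delta |t|} - 1$ for $t \in \mathbb{C}$.\\
(2) $\int |S_{n, \delta}|^2 \, d\omega_{n,x} \le \exp (C_{\delta} Y_n (x)^3)$.\\
(3) $|F S_{n, \delta}| \le \exp (C_{\delta} Y_n (x)^3) \, \| F \|_{n,x}$ on $\mathbb{R}$.\\
(4) For every $R \ge 1$, $|F(t)| \le \exp (C_R Y_n (x)^3) \, \| F \|_{n,x}$ for $t \in \mathbb{C}$ with $|t| \le R$.
\end{Lem}

\begin{proof}
Let $m_k \coloneqq \lceil \delta n k^{-4/3} / 4 \rceil$, and let
\[ S_{n, \delta} (t) \coloneqq \prod_{k \ge 1} \left( \frac{1}{m_k} \sum_{l=0}^{m_k - 1} e^{ilt/n} \right). \]
All but finitely many factors are $1$, and $\sum_k (m_k - 1) \le \delta n$.
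The coefficients of $S_{n, \delta}$ are nonnegative and their sum is $1$, which gives (1).
For real $t$ with $0 < |t| \le \pi n$, the $k$-th factor has modulus at most $\pi n / (m_k |t|) \le 4 \pi k^{4/3} / (\delta |t|)$.
This is at most $1/e$ if $k \le c_0 |\delta t|^{3/4}$, where $c_0 \coloneqq (4 \pi e)^{-3/4}$.
Hence,
\begin{equation}\label{eq:S}
|S_{n, \delta} (t)| \le \exp \left( 1 - c_0 |\delta t|^{3/4} \right), \ \ \ |t| \le \pi n.
\end{equation}
Let $Y \coloneqq Y_n (x)$.
By Young's inequality,
\begin{equation}\label{eq:Young}
Y \sqrt{1 + |t|} \le c_0 |\delta t|^{3/4} + C_{\delta} Y^3.
\end{equation}

(2) Cover $[- \pi n, \pi n)$ by intervals of length $1/2$, and use \eqref{eq:Y}, \eqref{eq:S} and \eqref{eq:Young}.

(3) Let $M$ be the maximum of $|F S_{n, \delta}|$ on $\mathbb{R}$, attained at $t_0 \in [- \pi n, \pi n)$.
Since $F S_{n, \delta} \in \mathcal{P}_{n, 2n}$, Bernstein's inequality shows that its derivative is bounded by $2M$ on $\mathbb{R}$.
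Hence $|F S_{n, \delta}| \ge M/2$ on $B(t_0, 1/4)$.
Integrating $|F S_{n, \delta}|^2$ over this interval and using \eqref{eq:Y} and \eqref{eq:S}, we obtain
\[ M^2 \exp \left( - Y \sqrt{1 + |t_0|} \right) \le C (1 + t_0^2) \exp \left( - 2 c_0 |\delta t_0|^{3/4} \right) \| F \|_{n,x}^2. \]
Now (3) follows from \eqref{eq:Young}.

(4) Let $\delta \coloneqq 1/(4R)$ and $|t| \le R$.
By (1), $|S_{n, \delta} (t)| \ge 1/2$.
By the maximum principle, $|F(t) S_{n, \delta} (t)| \le e^{2R} M$.
Hence (4) follows from (3).
\end{proof}

\section{Dual variables}\label{sec:dual}

\subsection{The transposed relation}

Let $\mathbb{A}$ be the group of the invertible affine maps of $\mathbb{R}$.
For a Borel set $E$, we consider the vector
\[ \mathbf{m} (E) \coloneqq \left( \mu (\gamma^{-1} (E)) \right)_{\gamma \in \mathbb{A}}. \]
Its coordinate $\gamma$ vanishes unless $E$ meets $\gamma ([0,1])$.
The equation \eqref{eq:ss} states that $\mathbf{m} (E)$ is fixed by the matrix $\mathbf{A}$ defined by $(\mathbf{A} \mathbf{m})_{\gamma} \coloneqq \sum_i p_i \, \mathbf{m}_{\gamma \circ f_i}$.
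Let $\mathbf{e}_{\gamma}$, $\gamma \in \mathbb{A}$, be the coordinate vectors.
For $k \ge 0$, we call the finitely supported vector
\[ \mathbf{y}_k (\gamma) \coloneqq ({}^t \! \mathbf{A})^k \, \mathbf{e}_{\gamma} = \sum_{\sigma \in (\mathcal{I}_N)^k} p_{\sigma} \, \mathbf{e}_{\gamma \circ f_{\sigma}} \]
the \textit{dual variable} of $\gamma$ at level $k$.
Then,
\begin{equation}\label{eq:duality}
\mu (\gamma^{-1} (E)) = \langle \mathbf{y}_k (\gamma), \mathbf{m} (E) \rangle.
\end{equation}
The first vector does not depend on $E$, and the second one does not depend on $\gamma$.

{\it In the rest of this section, $v_1$ and $v_2$ are increasing affine maps.}
We denote their slopes by $v_1'$ and $v_2'$.
For $a \in \{1,2\}$ and $t \in \mathbb{R}$, let $\gamma_{a,t} (x) \coloneqq v_a^{-1} (x) - t$, so that $\gamma_{a,t}^{-1} (x) = v_a (x + t)$.

\begin{Lem}\label{lem:dual}
For every $\epsilon > 0$, there are $k \ge 1$, a nonempty finite set $T \subset \mathbb{R}$ and a finite set $\Gamma \subset \mathbb{A}$ such that the dual variables $\mathbf{y}_k (\gamma_{a,t})$, $a \in \{1,2\}$, $t \in T$, are supported on $\Gamma$, and
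\[ \sum_{\gamma \in \Gamma} \ell (\gamma ([0,1])) \le \epsilon \, |T|. \]
\end{Lem}

\begin{proof}
Let $k \ge 1$, and let $D$ be the finite set of the numbers $v_a^{-1} (f_{\sigma} (0))$, where $a \in \{1,2\}$ and $\sigma \in (\mathcal{I}_N)^k$.
The additive group generated by $D$ is isomorphic to $\mathbb{Z}^d$ for some $d \ge 0$.
A sufficiently large box $T$ in this group satisfies $|D - T| \le 2 |T|$.
Let $\Gamma$ be the set of the maps $\gamma_{a,t} \circ f_{\sigma}$ with $t \in T$.
The value of such a map at $0$ lies in $D - T$.
Its slope is $r_{\sigma} / v_a'$, which takes at most $2 (k+1)^N$ values, since $r_{\sigma}$ does not depend on the order of the letters.
Hence the sum in the assertion is at most
\[ 4 (k+1)^N \, \frac{\max_i |r_i|^k}{\min \{ v_1', v_2' \}} \, |T|, \]
and it suffices to take $k$ large.
\end{proof}

\subsection{Types and independent frequencies}

Let $q \ge 1$ be an integer, and let $I_l \coloneqq [l/q, (l+1)/q)$ for the integers $l$ with $- q^2 \le l < q^2$.
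The \textit{$(n,q)$-type} of a point $x \in \mathbb{R}$ is the set of the pairs of integers $(l, m)$, where $- q^2 \le l < q^2$ and $0 \le m \le q^3$, such that
\begin{equation}\label{eq:type}
\mu \left( x + n^{-1} I_l \right) - \frac{m}{q^2} \, \mu \left( x + n^{-1} [-1, 1) \right) > 0.
\end{equation}
It describes the shape of $\mu$ near $x$ at scale $1/n$ with finite precision.
For fixed $q$, the types range over a finite set which does not depend on $n$.
The left hand side of \eqref{eq:type} is a linear form in the $2 q^2$ numbers $\mu (x + n^{-1} I_{l'})$.

For a finite set $T \subset \mathbb{R}$ and $x \in \mathbb{R}$, let $T(x) \coloneqq \{ t \in T : x + t \in [0,1] \}$.
We say that a continuous function $\xi : [0,1] \to \mathbb{R}$ has \textit{independent translates} if, for every finite set $T$ and almost every $x$, the numbers $\xi (x+t)$, $t \in T(x)$, are linearly independent over $\mathbb{Q}$.

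\begin{Lem}\label{lem:independent}
Assume that $v_1' \ne v_2'$, and that $v_1$ and $v_2$ map $[0,1]$ into $(0,1)$.
Then the derivative $\xi$ of $\vartheta \circ v_1 - \vartheta \circ v_2$ has independent translates.
\end{Lem}

\begin{proof}
The functions $((x - d_{-})(d_{+} - x))^{-1/2}$, for finitely many distinct pairs $d_{-} < d_{+}$, are linearly independent on every open interval on which they are all defined.
Otherwise, take a nontrivial linear relation with the smallest number of terms.
It has at least two terms, so some point belongs to the set $\{ d_{-}, d_{+} \}$ for some, but not all, of its terms.
Analytic continuation around this point changes the signs of exactly those terms.
By adding the two relations, we obtain a shorter nontrivial relation, which is a contradiction.

The function $x \mapsto (\vartheta \circ v_a)' (x + t)$ is of the above form, with $[d_{-}, d_{+}] = \gamma_{a,t} ([0,1])$.
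Since $v_1' \ne v_2'$, these intervals are distinct for distinct pairs $(a,t)$.
Let $T' \subset T$ be nonempty.
On the interior of the interval $\{ x : x + T' \subset [0,1] \}$, if it is nonempty, every nontrivial rational combination of $\xi (x+t)$, $t \in T'$, is therefore a real analytic function which is not identically zero.
Its zeros form a null set, and there are countably many such combinations.
\end{proof}

\begin{Prop}\label{prop:disjoint}
Assume that $\xi$ has independent translates.
Fix $q \ge 1$ and two types.
Let $\chi_n$ be the indicator function of the set of the points $x \in \mathbb{R}$ such that the $(n,q)$-types of $v_1 (x)$ and $v_2 (x)$ are these two types, respectively. Then,
\[ \lim_{R \to \infty} \limsup_{n \to \infty} \int_0^1 \left| \frac{1}{R} \int_0^R \chi_n (x + s/n) \, e^{i \xi (x) s} \, ds \right| dx = 0. \]
\end{Prop}

We consider the points $x + t$, $t \in T$, simultaneously.
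In Step 1, we count the patterns which $\chi_n$ can form on these points.
In Step 2, we compare them with independent random phases.

\begin{proof}
Let $0 < \epsilon < 1$, and take $k$, $T$ and $\Gamma$ as in Lemma \ref{lem:dual}.
For $\gamma \in \Gamma$, let $J_{\gamma}$ be the closed interval with the same midpoint as $\gamma ([0,1])$ and three times its length.
Let $\Gamma (x) \coloneqq \{ \gamma \in \Gamma : x \in J_{\gamma} \}$.
Then,
\begin{equation}\label{eq:averages}
\int_{\mathbb{R}} |T(x)| \, dx = |T|, \ \ \ \int_{\mathbb{R}} |\Gamma (x)| \, dx \le 3 \epsilon |T|.
\end{equation}

\textit{Step 1.}
Fix $R > 0$, and let $x \in \mathbb{R}$ and $0 \le s \le R$.
Let $E_{a,l} \coloneqq x + n^{-1} (s + I_l / v_a')$.
By \eqref{eq:duality},
\[ \mu \left( v_a (x + t + s/n) + n^{-1} I_l \right) = \langle \mathbf{y}_k (\gamma_{a,t}), \mathbf{m} (E_{a,l}) \rangle, \ \ \ t \in T. \]
If $n$ is larger than a number which does not depend on $x$ or $s$, then only the coordinates in $\Gamma (x)$ contribute to these pairings.
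Thus the vector $(\chi_n (x + t + s/n))_{t \in T(x)}$ is determined by which of $M(x) \coloneqq 4 q^2 (q^3 + 1) |T(x)|$ linear forms in $d(x) \coloneqq 4 q^2 |\Gamma (x)|$ real variables are positive.
The variables are $\mathbf{m} (E_{a,l})_{\gamma}$, $\gamma \in \Gamma (x)$.
The coefficients of the forms are given by the dual variables and \eqref{eq:type}, and they do not depend on $n$ or $s$.
Let $\mathcal{Z} (x) \subset \{0,1\}^{T(x)}$ be the set of the vectors obtained in this way when the variables range over all of $\mathbb{R}^{d(x)}$.
This set depends only on $T(x)$ and $\Gamma (x)$.

Any $d + 1$ linear forms $L_j$ on $\mathbb{R}^d$ satisfy a relation $\sum_j c_j L_j = 0$ with some $c_j > 0$.
Hence there is no point at which the positive forms among them are exactly those with $c_j > 0$.
The Sauer--Shelah lemma \cite{S72} states that a family of subsets of a set with $M$ elements which shatters no set with $d + 1$ elements has at most $\sum_{j \le d} \binom{M}{j}$ members.
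This sum is at most $\epsilon^{-d} (1 + \epsilon)^M$.
Therefore $\log |\mathcal{Z} (x)| \le d(x) \log (1 / \epsilon) + \epsilon M(x)$, and, by \eqref{eq:averages},
\begin{equation}\label{eq:patterns}
\int_{\mathbb{R}} \log |\mathcal{Z} (x)| \, dx \le C_q \, \epsilon \log (e / \epsilon) \, |T|.
\end{equation}

\textit{Step 2.}
For $x \in [0,1]$, let $A_{n,R} (x)$ be the absolute value in the assertion.
For $x \in \mathbb{R}$, define a continuous function on the torus $(\mathbb{R} / 2 \pi \mathbb{Z})^{T(x)}$ by
\[ G_x \left( (\theta_t)_t \right) \coloneqq \max_{\chi \in \mathcal{Z} (x)} \sum_{t \in T(x)} \chi_t \cos \theta_t. \]
The absolute value of a complex number is the real part of a suitable rotation of it.
Hence, by Step 1, for all large $n$ and every $x \in \mathbb{R}$,
\[ \sum_{t \in T(x)} A_{n,R} (x + t) \le \sup_{(\theta_t)_t} \frac{1}{R} \int_0^R G_x \left( (\theta_t + \xi (x+t) s)_t \right) ds. \]
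The right hand side does not depend on $n$, and it is at most $|T(x)|$.
For almost every $x$, the linear flow with the frequencies $\xi (x+t)$ is uniquely ergodic, by the Kronecker--Weyl theorem.
Thus, as $R \to \infty$, the right hand side converges to the expectation $\mathbb{E} [G_x]$ for independent uniform phases $\theta_t$.
Since $\mathbb{E} [\exp (\eta \cos \theta_t)] \le \exp (\eta^2 / 2)$, Jensen's inequality gives
\[ \eta \, \mathbb{E} [G_x] \le \log |\mathcal{Z} (x)| + \eta^2 |T(x)| / 2, \ \ \ \eta > 0. \]
Hence $\mathbb{E} [G_x] \le (2 |T(x)| \log |\mathcal{Z} (x)|)^{1/2}$.
We integrate over $x \in \mathbb{R}$, and use the dominated convergence theorem, the Cauchy--Schwarz inequality, \eqref{eq:averages} and \eqref{eq:patterns}.
This gives
\[ |T| \, \limsup_{R \to \infty} \limsup_{n \to \infty} \int_0^1 A_{n,R} (x) \, dx \le \left( 2 C_q \, \epsilon \log (e / \epsilon) \right)^{1/2} |T|. \]
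The assertion follows by dividing by $|T|$ and letting $\epsilon \to 0$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The proof is based on the identity \eqref{eq:reflection}.
We first show that its left hand side, after the removal of an explicit oscillating factor, is approximately a function of the type.
We then show that a ratio of the phases on its right hand side at two points varies slowly.
By Proposition \ref{prop:disjoint}, these two facts force $h_n$ to be small at one of the two points, and this gives $\alpha_n \to 0$.

\subsection{The localized Verblunsky coefficient}

{\it In this subsection, we fix a compact interval $I \subset (0,1)$ and a number $y > 0$, and $n$ is sufficiently large.}
For $x \in I$, let
\[ z_n (x) \coloneqq Z(x + iy/n) = e^{i (\vartheta (x) + \tau_n (x) / n)}, \ \ \ \tau_n (x) \coloneqq n \left( \vartheta (x + iy/n) - \vartheta (x) \right). \]
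As $n \to \infty$, $\tau_n (x)$ converges to $i y \vartheta' (x)$ uniformly on $I$.
Hence the function
\[ k_{n,x} (t) \coloneqq \frac{1}{n} \, \mathsf{P} \left( z_n (x), e^{i (\vartheta (x) + t/n)} \right) = \frac{1 - \exp (- 2 \im \tau_n (x) / n)}{n \, | e^{it/n} - e^{i \tau_n (x) / n} |^2} \]
converges to $2 y \vartheta' (x) / (t^2 + y^2 \vartheta' (x)^2)$, uniformly for $x \in I$ and bounded $t$, and
\begin{equation}\label{eq:k}
c \le (1 + t^2) \, k_{n,x} (t) \le C, \ \ \ x \in I, \ \ |t| \le \pi n.
\end{equation}
By \eqref{eq:k}, $\int_I \mathsf{P} (z_n (x), \zeta) \, dx \le C$ for every $\zeta \in \mathbb{T}$.
Since $|\varphi_j|^2 \, d\omega$ is a probability measure,
\begin{equation}\label{eq:W}
\int_I W_j (z_n (x)) \, dx \le C, \ \ \ j \ge 0.
\end{equation}
For $0 \le j \le n$, let
\[ \mathcal{E}_{n,j} (x) \coloneqq \frac{E_j (z_n (x))}{n \, u_{1/n} (x)} = \min \left\{ \int |F|^2 k_{n,x} \, d\omega_{n,x} : F \in \mathcal{P}_{n,j}, \ F(\tau_n (x)) = 1 \right\}. \]

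\begin{Lem}\label{lem:E}
Let $n/2 \le j \le n$. Then,\\
(1) $|\log \mathcal{E}_{n,j} (x)| \le C Y_n (x)^3$ for $x \in I$.\\
(2) For every $Y \ge 1$, the integral of $\mathcal{E}_{n,j} - \mathcal{E}_{n,n}$ over $\{ x \in I : Y_n (x) \le Y \}$ is at most $C_Y (n - j) / n$.\\
(3) It holds that
\[ \int_I \left| \log \left( n \, u_{1/n} (x) \, |\varphi_n^{*} (z_n (x))|^2 \right) \right| dx \le C. \]
\end{Lem}

\begin{proof}
By Lemma \ref{lem:growth} (1), we can fix $\delta_0 \in (0, 1/4]$ such that $|S_{n, \delta_0} (\tau_n (x))| \ge 1/2$ for $x \in I$.
Let $Q$ be the polynomial which is $S_{n, \delta_0} / S_{n, \delta_0} (\tau_n (x))$ in the variable $t$.
Then $\deg Q \le n/4$ and $Q(z_n (x)) = 1$, and, by Lemma \ref{lem:growth} (2),
\begin{equation}\label{eq:test}
\int_{\mathbb{T}} |Q|^2 \, d\omega \le u_{1/n} (x) \exp (C Y_n (x)^3).
\end{equation}

(1) The upper bound follows from \eqref{eq:k} and \eqref{eq:test}.
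The lower bound follows from \eqref{eq:k} and Lemma \ref{lem:growth} (4) at the point $\tau_n (x)$.

(2) By Lemma \ref{lem:circle} (3) and \eqref{eq:test},
\[ \mathcal{E}_{n,j} (x) - \mathcal{E}_{n,n} (x) \le \frac{\exp (C Y_n (x)^3)}{n} \sum_{l=j}^{n-1} W_l (z_n (x)). \]
Now use \eqref{eq:W}.

(3) We have $1 - |z_n (x)|^2 \ge c/n$.
By Lemma \ref{lem:circle} (2) and (3), \eqref{eq:test} and (1),
\[ - C Y_n (x)^3 \le \log \left( n \, u_{1/n} (x) \, |\varphi_n^{*} (z_n (x))|^2 \right) \le C Y_n (x)^3 + W_n (z_n (x)). \]
The assertion follows from Lemma \ref{lem:Y} and \eqref{eq:W}.
\end{proof}

Let $F_{n,x} \in \mathcal{P}_{n,n}$ be the minimizer for $\mathcal{E}_{n,n} (x)$.
It is $Q_{n,z}$ for $z = z_n (x)$, written in the variable $t$.
We define the \textit{localized Verblunsky coefficient} by
\begin{equation}\label{eq:Lambda}
\Lambda_{n,y} (x) \coloneqq e^{- i n \vartheta (x)} \, z^n \, \overline{Q_{n,z} (1 / \overline{z})} = e^{i \tau_n (x)} \, \overline{F_{n,x} \big( \overline{\tau_n (x)} \big)}, \ \ \ z = z_n (x).
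\end{equation}
By Lemma \ref{lem:circle} (1), $|\Lambda_{n,y}| \le 1$.

\begin{Prop}\label{prop:local}
For every $\epsilon > 0$, there is an integer $q \ge 1$ with the following property.
For all large $n$, there is a function $\widetilde{\Lambda}_n$ on $I$ with $|\widetilde{\Lambda}_n| \le 1$, whose value at $x$ depends only on $\lfloor qx \rfloor$ and on the $(n,q)$-type of $x$, such that
\[ \int_I | \Lambda_{n,y} (x) - \widetilde{\Lambda}_n (x) | \, dx \le 3 \epsilon. \]
\end{Prop}

We multiply a minimizer of slightly smaller degree by $S_{n, \delta}^2$.
The product is concentrated near $t = 0$, and it is almost minimizing at any two points at which the shapes of $\mu$ are close.

\begin{proof}
By Lemma \ref{lem:Y}, we can fix $Y$ such that $\ell (\{ x \in I : Y_n (x) > Y \}) \le \epsilon / 2$ for every $n$.
In this proof, the constants $C$ may depend on $Y$, but not on the small number $\delta \in (0, 1/8]$ chosen below.
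Let $n' \coloneqq \lfloor (1 - 2 \delta) n \rfloor$ and
\[ \mathcal{G}_n \coloneqq \left\{ x \in I : Y_n (x) \le Y, \ \mathcal{E}_{n, n'} (x) - \mathcal{E}_{n,n} (x) \le \sqrt{\delta} \right\}. \]
By Lemma \ref{lem:E} (2) and Markov's inequality, $\ell (I \setminus \mathcal{G}_n) \le \epsilon / 2 + C \sqrt{\delta}$ for large $n$.

Let $n = n_j \to \infty$ and $q_j \to \infty$.
Let $x_j, x_j' \in \mathcal{G}_n$ be points of the same $(n, q_j)$-type with $|x_j - x_j'| \le 1 / q_j$.
We claim that, if $\delta$ is small, then
\begin{equation}\label{eq:claim}
\limsup_{j \to \infty} | \Lambda_{n,y} (x_j) - \Lambda_{n,y} (x_j') | \le C \delta^{1/4}.
\end{equation}
In proving this, we may pass to subsequences.

\textit{Step 1.}
We may assume that $x_j$ and $x_j'$ converge to a point $x_{*}$.
By \eqref{eq:Y}, we may also assume that $\omega_{n, x_j}$ and $\omega_{n, x_j'}$ converge vaguely to Radon measures $\nu$ and $\nu'$ on $\mathbb{R}$.
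We show that $\nu' = \varkappa \nu$ for some $\varkappa \in [C^{-1}, C]$.

Let $\mu_j (E) \coloneqq \mu (x_j + n^{-1} E) / (2 u_{1/n} (x_j))$, and define $\mu_j'$ in the same way from $x_j'$.
On bounded sets and for large $j$, $\omega_{n, x_j}$ is the image of $\mu_j$ under $s \mapsto n (\vartheta (x_j + s/n) - \vartheta (x_j))$.
These maps converge locally uniformly to $s \mapsto \vartheta' (x_{*}) s$.
Hence $\mu_j$ and $\mu_j'$ converge vaguely to the images of $\nu$ and $\nu'$ under $t \mapsto t / \vartheta' (x_{*})$.
The numbers $\mu_j ([-1,1))$ and $\mu_j' ([-1,1))$ lie in $[C^{-1}, C]$, by \eqref{eq:Y} and Lemma \ref{lem:u} (1) and (2).

Fix a bounded interval, and consider the intervals $I_l$ for $q = q_j$ which meet it.
Their number is $O(q_j)$.
For large $j$, the ratios $\mu_j (I_l) / \mu_j ([-1,1))$ and $\mu_j' (I_l) / \mu_j' ([-1,1))$ are at most $q_j$.
Since the types agree, these ratios differ by at most $q_j^{-2}$.
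Therefore, $\mu_j / \mu_j ([-1,1))$ and $\mu_j' / \mu_j' ([-1,1))$ have the same vague limit points.
This proves that $\nu' = \varkappa \nu$.

\textit{Step 2.}
By Lemma \ref{lem:E} (1), we may assume that $\mathcal{E}_{n,n} (x_j) \to \mathcal{E}$ and $\mathcal{E}_{n,n} (x_j') \to \mathcal{E}'$, where $\mathcal{E}, \mathcal{E}' \le C$.
By exchanging $x_j$ and $x_j'$ if necessary, we may assume that $\varkappa \mathcal{E} \le \mathcal{E}'$.

Let $G_j \in \mathcal{P}_{n,n}$ be the product of $S_{n, \delta}^2$ and the minimizer for $\mathcal{E}_{n, n'} (x_j)$.
By \eqref{eq:k} and Lemma \ref{lem:growth} (1), (3) and (4), $|G_j| \le C_{\delta} |S_{n, \delta}|$ on $\mathbb{R}$, and $(G_j)$ is locally bounded on $\mathbb{C}$.
We may assume that $G_j$ converges locally uniformly to an entire function $G$.
Let $\tau \coloneqq i y \vartheta' (x_{*})$, which is the common limit of $\tau_n (x_j)$ and $\tau_n (x_j')$.
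By Lemma \ref{lem:growth} (1), $|G(\tau) - 1| \le C \delta$.

Let $k_{*}$ be the common limit of $k_{n, x_j}$ and $k_{n, x_j'}$.
By \eqref{eq:k} and Lemma \ref{lem:growth} (2), the contribution of $\{ |t| > R \}$ to each of the following two integrals on the left is at most $C_{\delta} R^{-2}$.
Hence,
\[ \int |G_j|^2 k_{n, x_j} \, d\omega_{n, x_j} \to \mathcal{M} \coloneqq \int |G|^2 k_{*} \, d\nu, \ \ \ \int |G_j|^2 k_{n, x_j'} \, d\omega_{n, x_j'} \to \varkappa \mathcal{M}. \]
Since $|S_{n, \delta}| \le 1$ on $\mathbb{R}$ and $x_j \in \mathcal{G}_n$, we have $\mathcal{M} \le \mathcal{E} + \sqrt{\delta}$.
Thus, for small $\delta$,
\[ \frac{\mathcal{M}}{|G(\tau)|^2} \le \mathcal{E} + C \sqrt{\delta}, \ \ \ \frac{\varkappa \mathcal{M}}{|G(\tau)|^2} \le \mathcal{E}' + C \sqrt{\delta}. \]

Let $x$ stand for either $x_j$ or $x_j'$.
The function $F \coloneqq G_j / G_j (\tau_n (x))$ is admissible for $\mathcal{E}_{n,n} (x)$.
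The minimizer $F_{n,x}$ is orthogonal to $F - F_{n,x}$ in $L^2 (k_{n,x} \, d\omega_{n,x})$, and hence
\[ \int |F - F_{n,x}|^2 k_{n,x} \, d\omega_{n,x} = \int |F|^2 k_{n,x} \, d\omega_{n,x} - \mathcal{E}_{n,n} (x) \le C \sqrt{\delta} + o(1). \]
By \eqref{eq:k} and Lemma \ref{lem:growth} (4), whose constant does not depend on $\delta$,
\[ \left| F_{n,x} \big( \overline{\tau_n (x)} \big) - \frac{G(\overline{\tau})}{G(\tau)} \right| \le C \delta^{1/4} + o(1). \]
This holds for both choices of $x$, and \eqref{eq:claim} follows from \eqref{eq:Lambda}.

\textit{Step 3.}
Fix $\delta$ so small that $\ell (I \setminus \mathcal{G}_n) \le \epsilon$ for large $n$, and that the right hand side of \eqref{eq:claim} is smaller than $\epsilon$.
By the claim, there is $q$ such that, for all large $n$, the values of $\Lambda_{n,y}$ differ by at most $\epsilon$ at any two points of $\mathcal{G}_n$ which have the same $(n,q)$-type and the same value of $\lfloor qx \rfloor$.
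These two data define a finite partition of $I$.
On each class which meets $\mathcal{G}_n$, let $\widetilde{\Lambda}_n$ be the value of $\Lambda_{n,y}$ at one point of the intersection.
On the other classes, let it be $0$.
This function has the required properties.
\end{proof}

\subsection{Slowly varying factors}

In the rest of this section, $n$ ranges over an infinite set of positive integers, which we may replace by an infinite subset.
For a uniformly bounded sequence $(B_n)$ of continuous functions on $\mathbb{H}$ and $y > 0$, let
\[ \osc_y (B_n) \coloneqq \sup_{s \ge 0} \, \limsup_{n \to \infty} \int_0^1 \left| B_n \left( x + \frac{s + iy}{n} \right) - B_n \left( x + \frac{iy}{n} \right) \right| dx. \]
We say that $(B_n)$ is \textit{slow} if $\osc_y (B_n) \to 0$ as $y \to \infty$.
Subsequences, sums, products and complex conjugates of slow sequences are slow.

\begin{Lem}\label{lem:slow}
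Every uniformly bounded sequence $(B_n)$ of holomorphic functions on $\mathbb{H}$ has a slow subsequence.
\end{Lem}

\begin{proof}
The functions $G_n (w) \coloneqq B_n (w) / (w + i)$ are bounded in the Hardy space $H^2 (\mathbb{H})$.
By the Paley--Wiener theorem, $G_n (w) = (2 \pi)^{-1/2} \int_0^{\infty} e^{i \eta w} \widehat{G}_n (\eta) \, d\eta$, where $(\widehat{G}_n)$ is bounded in $L^2$.
Let $\pi_n$ be the image of $|\widehat{G}_n (\eta)|^2 \, d\eta$ under $\eta \mapsto \eta / n$.
Along a subsequence, $\pi_n$ converges vaguely to a finite measure $\pi_{\infty}$ on $[0, \infty)$.
By Plancherel's theorem, for $s \ge 0$ and $y > 0$,
\begin{align*}
\lim_{n \to \infty} \int_{\mathbb{R}} \left| G_n \left( x + \frac{s + iy}{n} \right) - G_n \left( x + \frac{iy}{n} \right) \right|^2 dx &= \int_{[0, \infty)} |e^{i s \eta} - 1|^2 e^{- 2 y \eta} \, \pi_{\infty} (d\eta) \\
&\le 4 \int_{(0, \infty)} e^{- 2 y \eta} \, \pi_{\infty} (d\eta).
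\end{align*}
The last term does not depend on $s$, and it tends to $0$ as $y \to \infty$.
The assertion follows from this and the identity
\[ B_n (w') - B_n (w) = (w + i)(G_n (w') - G_n (w)) + (w' - w) G_n (w'). \qedhere \]
\end{proof}

We say that a map $v$ is an \textit{interior branch} if $v = f_{\sigma}$ for a word $\sigma$ such that $r_{\sigma} > 0$ and $J(\sigma) \subset (0,1)$.
Such a map also acts on $\mathbb{H}$.

\begin{Lem}\label{lem:phase}
Let $v_1$ and $v_2$ be interior branches.
Let $H_n$ be a holomorphic logarithm of $(\varphi_n^{*} \circ Z \circ v_1) / (\varphi_n^{*} \circ Z \circ v_2)$ on $\mathbb{H}$, and let $\Omega_n \coloneqq \exp (2 i \im H_n)$.
Then $(\Omega_n)$ has a slow subsequence.
\end{Lem}

By Lemma \ref{lem:compare}, the real part of $H_n$ is bounded in the mean near $[0,1]$.
This allows us to write the main part of $\exp (H_n)$ as a quotient of two bounded holomorphic functions.

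\begin{proof}
Let $\psi_n (x) \coloneqq \re H_n (x + i/n)$ for $x \in \mathbb{R}$.
We apply Lemma \ref{lem:E} (3) with $I = v_a ([0,1])$ and $y = v_a'$ for $a \in \{1,2\}$.
It shows that
\[ 2 \psi_n + \log u_{1/n} \circ v_1 - \log u_{1/n} \circ v_2 \]
is bounded in $L^1 ([0,1], \ell)$.
Hence, by Lemma \ref{lem:compare},
\begin{equation}\label{eq:psi-L1}
\int_0^1 |\psi_n (x)| \, dx \le C.
\end{equation}
If $z = Z(w)$, then $4 \im w = (|z|^{-2} - 1) \im z$, so that $1 - |z|^2 \ge \min \{ 3/4, 2 \im w \}$.
By this and Lemma \ref{lem:circle} (4),
\begin{equation}\label{eq:psi-sup}
|\psi_n (x)| \le C \log (2n), \ \ \ x \in \mathbb{R}.
\end{equation}

Let $\psi_n^{+}$ and $\psi_n^{-}$ be the positive and the negative parts of $\psi_n$.
For $w \in \mathbb{H}$, let
\[ H_n^{\pm} (w) \coloneqq \frac{i}{\pi} \int_0^1 \frac{\psi_n^{\pm} (t)}{w - t} \, dt, \ \ \ H_n^0 (w) \coloneqq H_n (w + i/n) - H_n^{+} (w) + H_n^{-} (w). \]
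The shift by $i/n$ only changes $y$ by $1$ in the definition of $\osc_y$.
Hence it suffices to show that the three sequences $\exp (2 i \im H_n^0)$ and $\exp (2 i \im H_n^{\pm})$ are slow along a subsequence.

For fixed $n$, $\re H_n$ is bounded, since $\varphi_n^{*}$ has no zeros in the closed unit disc.
Thus $\re H_n^0$ is the Poisson integral of the restriction of $\psi_n$ to $\mathbb{R} \setminus [0,1]$.
By \eqref{eq:psi-sup},
\[ |(H_n^0)' (w)| \le \frac{1}{\pi} \int_{\mathbb{R} \setminus [0,1]} \frac{|\psi_n (t)|}{|w - t|^2} \, dt \le \frac{C \log (2n)}{\min \{ \re w, 1 - \re w \}}, \ \ \ 0 < \re w < 1. \]
By the bounded convergence theorem, $\osc_y (\exp (2 i \im H_n^0)) = 0$ for every $y > 0$.

The function $\re H_n^{\pm}$ is the Poisson integral of $\psi_n^{\pm} 1_{[0,1]} \ge 0$.
Hence $B_n^{\pm} \coloneqq \exp (- H_n^{\pm})$ is bounded by $1$, and, by Lemma \ref{lem:slow}, we may assume that $(B_n^{\pm})$ is slow.
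Let $L > 0$.
By \eqref{eq:psi-L1} and Markov's inequality, on every horizontal line we have $|B_n^{\pm}| \ge e^{-L}$ outside a set of length at most $C / L$.
We have $\exp (2 i \im H_n^{\pm}) = \overline{B_n^{\pm}} / B_n^{\pm}$, and $|\overline{z} / z - \overline{z'} / z'| \le 2 |z - z'| / |z|$ for nonzero $z$ and $z'$.
Therefore,
\[ \osc_y (\exp (2 i \im H_n^{\pm})) \le 2C / L + 2 e^L \osc_y (B_n^{\pm}). \]
We let $y \to \infty$ and then $L \to \infty$.
\end{proof}

\subsection{Completion of the proof}

We recall that $h_n = \beta_n - \overline{g_n}$ is a harmonic function on $\mathbb{D}$, that $|h_n| \le 2$, and that $h_n (0) = - \alpha_{n-1}$.

\begin{Prop}\label{prop:pair}
Let $v_1$ and $v_2$ be interior branches with different slopes.
Then every infinite set of positive integers has an infinite subset along which
\[ \lim_{y \to \infty} \limsup_{n \to \infty} \int_0^1 \prod_{a=1}^{2} \left| h_n \left( Z(v_a (x + iy/n)) \right) \right|^2 dx = 0. \]
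\end{Prop}

\begin{proof}
Let $\Omega_n$ be as in Lemma \ref{lem:phase}, and define functions on $\mathbb{H}$ by
\[ D_{n,a} \coloneqq \left( h_n (1 - \beta_n g_n) \right) \circ Z \circ v_a, \ \ \ \Xi_n \coloneqq \Omega_n \, D_{n,1} \, \overline{D_{n,2}}. \]
Then $|\Xi_n| \le 16$.
We apply Lemma \ref{lem:slow} to $\beta_n \circ Z \circ v_a$ and $g_n \circ Z \circ v_a$, and we use Lemma \ref{lem:phase}.
Thus we may assume that $(\Xi_n)$ is slow.

Fix $y > 0$, and let $\mathcal{J}_n$ be the integral in the assertion.
Let $\Theta \coloneqq \vartheta \circ v_1 - \vartheta \circ v_2$, which is smooth near $[0,1]$, and let $\xi \coloneqq \Theta'$.
Let
\[ U_n (x) \coloneqq \Lambda_{n, v_1' y} (v_1 (x)) \, \overline{\Lambda_{n, v_2' y} (v_2 (x))}, \ \ \ x \in [0,1], \]
and let $U_n \coloneqq 0$ outside $[0,1]$.
By \eqref{eq:reflection} and \eqref{eq:Lambda},
\[ \mathcal{J}_n = \int_0^1 U_n (x) \, e^{i n \Theta (x)} \, \overline{\Xi_n (x + iy/n)} \, dx. \]
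Let $R > 0$ and $0 \le s \le R$.
Replacing $x$ by $x + s/n$ in the integrand changes this integral by $O(R/n)$.
Moreover, $n \Theta (x + s/n) = n \Theta (x) + \xi (x) s + O(R^2 / n)$.
We average over $s$, and we use the definition of $\osc_y$ and Fatou's lemma.
This gives
\begin{equation}\label{eq:J}
\limsup_{n \to \infty} \mathcal{J}_n \le \osc_y (\Xi_n) + 16 \limsup_{n \to \infty} \int_0^1 \left| \frac{1}{R} \int_0^R U_n (x + s/n) \, e^{i \xi (x) s} \, ds \right| dx.
\end{equation}

Let $\epsilon > 0$.
We apply Proposition \ref{prop:local} to the two factors of $U_n$.
Step 3 of its proof applies to every sufficiently large $q$, so we may use the same $q$ for both factors.
Hence, for large $n$, $U_n$ is within distance $\epsilon$ in $L^1 ([0,1], \ell)$ of a sum, over the finitely many pairs of types, of functions of the form $c_n \chi_n$.
Here $\chi_n$ is as in Proposition \ref{prop:disjoint}, and $c_n$ is a step function bounded by $1$ whose jumps lie in a finite set independent of $n$.
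Outside a set of points $x$ of measure $O(R/n)$, we have $x + s/n \in [0,1]$ and $c_n (x + s/n) = c_n (x)$ for all $s \in [0,R]$.
Therefore, by Lemma \ref{lem:independent} and Proposition \ref{prop:disjoint}, the limit superior as $R \to \infty$ of the last term of \eqref{eq:J} is at most $16 \epsilon$.

Since $\epsilon$ is arbitrary, $\limsup_n \mathcal{J}_n \le \osc_y (\Xi_n)$.
The right hand side tends to $0$ as $y \to \infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:Geronimus}, it suffices to show that $\alpha_n \to 0$.
Assume that this fails.
Then, along a subsequence, $h_n$ converges locally uniformly on $\mathbb{D}$ to a bounded harmonic function $h$ with $h(0) \ne 0$.
Since $h(\overline{z}) = \overline{h(z)}$, the nontangential boundary values of $h$ are nonzero on a subset of the upper semicircle of positive measure.
Hence the boundary function $h^{\circ} \in L^{\infty} (\mathbb{R})$ of $h \circ Z$ has a Lebesgue point $x_0 \in (0,1)$ with $c_1 \coloneqq |h^{\circ} (x_0)| / 3 > 0$.

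There are arbitrarily long words $\sigma$ with $x_0 \in J(\sigma)$.
If $r_{\sigma} < 0$, then we append a letter $i$ with $r_i < 0$, which replaces $J(\sigma)$ by a subinterval of relative length at least $r_{*}$.
The means of $h^{\circ}$ over the resulting intervals converge to $h^{\circ} (x_0)$.
Fix an integer $M \ge 4 / c_1$.
By the above, there are interior branches $v_1, \dots, v_M$ with pairwise different slopes such that
\[ \left| \int_0^1 h^{\circ} (v_a (x)) \, dx \right| > 2 c_1, \ \ \ 1 \le a \le M. \]

For $y > 0$, let $\eta_{n,a,y} (x) \coloneqq h_n (Z(v_a (x + iy/n)))$.
We apply Proposition \ref{prop:pair} successively to the finitely many pairs of these branches.
We obtain a further subsequence and a number $y > 0$ such that
\begin{equation}\label{eq:small}
\limsup_{n \to \infty} \sum_{1 \le a < a' \le M} \int_0^1 |\eta_{n,a,y}|^2 \, |\eta_{n,a',y}|^2 \, d\ell < c_1^4.
\end{equation}

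For this $y$, the harmonic functions $w \mapsto h_n (Z(v_a (w + iy/n)))$ are uniformly bounded, and they converge pointwise on $\mathbb{H}$ to $h \circ Z \circ v_a$.
The Poisson kernels span a dense subspace of $L^1 (\mathbb{R})$.
Hence the boundary functions $\eta_{n,a,y}$ converge to $h^{\circ} \circ v_a$ in the weak-$*$ topology.
Thus $\int_0^1 |\eta_{n,a,y}| \, d\ell \ge 2 c_1$ for large $n$.
Since $|\eta_{n,a,y}| \le 2$, the set $A_a \coloneqq \{ x \in [0,1] : |\eta_{n,a,y} (x)| \ge c_1 \}$ has measure at least $c_1 / 2$.
By Bonferroni's inequality,
\[ \sum_{a < a'} \ell (A_a \cap A_{a'}) \ge \sum_{a} \ell (A_a) - 1 \ge \frac{M c_1}{2} - 1 \ge 1. \]
Therefore the sum in \eqref{eq:small} is at least $c_1^4$ for large $n$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Bernoulli}]
If $\lambda \ge 1/2$, then $[0, \lambda] \cup [1 - \lambda, 1] = [0,1]$.
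Hence the support of $\nu_{\lambda, p}$ is $[0,1]$, and Theorem \ref{thm:main} applies.
\end{proof}

\section{Remarks}\label{sec:rem}

\begin{Rem}[Asymptotics of the polynomials]
Theorem \ref{thm:main} and the standard properties of the Nevai class \cite{N79} give the following for every self-similar measure $\mu$ with support $[0,1]$.
The ratios $P_{n+1} (z) / P_n (z)$ converge locally uniformly on $\mathbb{C} \setminus [0,1]$ to the branch of $2z - 1 + 2 \sqrt{z^2 - z}$ whose modulus is larger than $1$.
The measures $P_n^2 \, d\mu$ converge weakly to the arcsine distribution on $[0,1]$.
\end{Rem}

\begin{Rem}[The speed of convergence]
Our proof does not give a rate in Theorem \ref{thm:main}.
Since $\varphi_n^{*} (0)^{-2}$ is the product of $1 - \alpha_k^2$ over $0 \le k \le n-1$, Lemma \ref{lem:circle} (4) and \eqref{eq:Geronimus} give
\[ \sum_{k=1}^{n} \left( (a_k - 1/4)^2 + (b_k - 1/2)^2 \right) = O(\log n). \]
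This bound alone would allow a deviation of fixed size along a lacunary sequence of degrees, which is what Theorem \ref{thm:main} excludes.
If $\mu$ is singular, then these sums are unbounded by the theorem of Killip and Simon \cite{KS03}.
\end{Rem}

\begin{Rem}[The role of the interval]
Lemma \ref{lem:independent} uses the branch points of the local frequency $\vartheta' (x)$ of the polynomials on an interval.
If $\mu$ is transferred to $\mathbb{T}$ by $x \mapsto e^{2 \pi i x}$, then the corresponding frequency is constant, and our proof does not apply.
No decay of the Fourier transform of $\mu$ is used.
Indeed, there is no such decay for the singular measures in \cite{E39}.
\end{Rem}

\begin{Rem}[Related ideas]\label{rem:related}
(1) In \cite{O26}, the dual variable of each system is one-dimensional, and averages are computed from a stationary distribution of the dual variables.
We share with that paper the separation of the position from the local shape by means of transposed matrices.
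The counting in Lemma \ref{lem:dual} and Proposition \ref{prop:disjoint} takes the place of the stationary distribution.
Proposition \ref{prop:disjoint} is a finite form of Furstenberg's principle that processes of zero entropy are disjoint from independent processes \cite{F67}.\\
(2) The proof of Lemma \ref{lem:compare} turns a one-sided pointwise bound and a bound for the means into a bound in $L^1$.
This follows the argument of Dekking and Host \cite{DH91} for branching random walks.\\
(3) The identities in Lemma \ref{lem:circle} belong to the theory of Schur functions on the unit circle; see Khrushchev \cite{K01} and \cite{S05}.
Extremal problems localized by the Poisson kernel are related to the entropy function of Bessonov and Denisov \cite{BD21}.
The right hand side of \eqref{eq:reflection} is a reflection coefficient, and the idea of proving convergence of the coefficients through the absence of reflection appears in Remling's work \cite{R11} for absolutely continuous spectrum.\\
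(4) The functions $S_{n, \delta}$ are fast decreasing polynomials in the sense of Ivanov and Totik \cite{IT90}.
Their use for the localization of Christoffel functions is standard; see \cite{MNT91}.
That the local behavior of a measure determines scaling limits of Christoffel--Darboux kernels is the theme of Eichinger, Luki\'c and Woracek \cite{ELW24}.
Proposition \ref{prop:local} is a statement of this kind in which the existence of a unique tangent measure is not assumed.
\end{Rem}

\end{document}
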